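\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}

\title[The positive mass theorem outside a thin set]{Area minimizing graphs and the positive mass theorem outside a thin set at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

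\begin{document}

\begin{abstract}
In this paper, we prove that the positive mass theorem and its rigidity statement remain true, in every dimension $n\ge 3$, when asymptotic flatness is dropped on an unbounded set $F\subset\R^n$. We require that $U=\R^n\setminus F$ is a uniform domain, that $F$ has density zero at infinity, and that $\int_{B_r}\dist(x,U)^2dx=O(r^4)$. On the part of the manifold which replaces $F$ we assume only completeness and nonnegative scalar curvature. Additionally, we show that the exponent $4$ is optimal in every dimension. The main tool is a chart built from area minimizing graphs asymptotic to hyperplanes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positive mass theorem of Schoen--Yau \cite{SY79} and Witten \cite{Wi81} says that a complete asymptotically flat (AF for short) manifold with nonnegative scalar curvature has nonnegative ADM mass, and that only $\R^n$ has mass zero. A related conjecture of Schoen predicts that such a manifold is flat once it contains a noncompact area minimizing boundary. This holds for $n=3$ \cite{CCE16} and fails in higher dimensions \cite{EK23}. In fact, He, Shi and Yu \cite{HSY24,HSY26} showed that area minimizing hypersurfaces asymptotic to coordinate hyperplanes foliate the complement of a slab. They recover the conjecture for globally minimizing hypersurfaces by proving that the metric is flat outside a slab, and a decay hypothesis then ensures that the slab carries no mass. In the opposite direction, the most stable counterexamples in \cite{EK23} are obtained by hiding all of the mass in a cone. Both arguments lead to the same question: \emph{how large a part of infinity can be ignored in the positive mass theorem?}

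Suppose that the metric is known to be AF outside a closed set $F\subset\R^n$, and that nothing is known about what replaces $F$. If $F$ is bounded, the mass is still nonnegative. This is the positive mass theorem with arbitrary ends, see \cite{LUY24,LLU23,Zhu23} for $n\le7$ and \cite{BW26} for higher dimensions. If $F$ is a cone, the theorem fails: Carlotto and Schoen \cite{CS16} constructed nonflat scalar-flat metrics which are Euclidean outside $F$, see also \cite{LL26}. Carlotto \cite[Open Problem 3.14]{Ca21} asked about localization in smaller regions, and Mao and Tao \cite{MT22} localized vacuum initial data in the sector $\{|x'|\le x_n^\alpha\}$ for $\alpha>\frac3{n+1}$. We give a criterion which applies to sets with no symmetry or convexity.

Recall that a domain $U\subset\R^n$ is \emph{uniform} if there is $C_0$ such that any $x,x'\in U$ are joined by a unit speed curve $c:[0,\ell]\to U$ with $\ell\le C_0|x-x'|$ and $\dist(c(t),\partial U)\ge\min\{t,\ell-t\}/C_0$.

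\begin{definition}\label{def:thin}
A closed set $F\subset\R^n$ is \emph{thin} if $U=\R^n\setminus F$ is a uniform domain and, as $r\to\infty$,
\begin{equation}\label{eq:thin}
|F\cap B_r|=o(r^n),\qquad \int_{F\cap B_r}\dist(x,U)^2\,dx=O(r^4).
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $F\subset\R^n$ be thin, and let $g_0$ be an AF metric on $\R^n$ of order $\tau>\frac{n-2}2$ with ADM mass $m$. Suppose that $(\R^n\setminus F,g_0)$ embeds isometrically into a complete connected manifold $(M^n,g)$ with nonnegative scalar curvature. Then $m\ge0$, and if $m=0$ then $(M,g)$ is isometric to the flat $\R^n$.
\end{theorem}

The rest of $M$ may have any topology and any number of ends, and it need not resemble $F$ in any metric sense. No curvature condition is imposed on $g_0$ in $F$, and $M$ need not be spin. Taking $g_0$ Euclidean, we get an obstruction to the localization of gravity.

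\begin{corollary}\label{cor:flat}
A complete connected $n$-manifold with nonnegative scalar curvature which contains an isometric copy of the complement of a thin set in $\R^n$ is isometric to $\R^n$.
\end{corollary}

Thinness is invariant under bi-Lipschitz maps of $\R^n$. If $n\le4$, every set of density zero with bounded inradius and uniform complement is thin. For $1\le k\le n-2$ and $0\le\alpha<1$ let
\[
F_{k,\alpha}=\{(z,x')\in\R^k\times\R^{n-k}:\ |x'|\le(1+|z|)^\alpha\}.
\]
For this set the integral in \eqref{eq:thin} grows like $r^{k+\alpha(n-k+2)}$. The next theorem shows that the exponent $4$ cannot be increased in any dimension.

\begin{theorem}\label{thm:sharp}
If $k+\alpha(n-k+2)\le4$, then $F_{k,\alpha}$ is thin. Otherwise $\R^n$ carries two complete metrics with nonnegative scalar curvature, such that
\begin{itemize}
\item the first is not flat and is Euclidean outside $F_{k,\alpha}$;
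\item the second is a Schwarzschild metric of negative mass outside $F_{k,\alpha}$.
\end{itemize}
\end{theorem}

Thus a tube around a subspace of codimension at least two can be ignored exactly when the subspace has dimension at most $4$, and for $k=1$ we recover the exponent of \cite{MT22}. Some connectivity of $U$ is needed in Theorem \ref{thm:main}. For $n=4,5$ a slab satisfies \eqref{eq:thin}, but for a bump function $\zeta\ge0$ the metric $dz^2+(1+\zeta(x_n)(1+|z|^2)^{-1/2})^2dx_n^2$ is Euclidean outside a slab, is not flat, and has nonnegative scalar curvature.

The exponent $4$ is visible in the linearized problem. If a perturbation $h$ is supported in $F$, then integrating its linearized scalar curvature against a cutoff at scale $r$ gives at most $Cr^{-2}\int|h|$. By Hardy's inequality, this is bounded by $Cr^{-2}\|\dist(\cdot,U)\|_{L^2(B_r)}\|\partial h\|_{L^2}$. In Theorem \ref{thm:main} there is no tensor $h$ to work with, and we have to produce one. We blow up a distant point $p\in U$ with a Green's function, as in \cite{SY88}. The mass of the new end is nonnegative, and it is large only if the unknown region conducts worse than $F$. Area minimizing graphs asymptotic to hyperplanes give coordinates whose Hessians are controlled by this mass. This step follows Wang and Zhang \cite{WZ26}, who used such graphs to extend the stability theorem of Dong and Song \cite{DS25} to all dimensions. We then straighten these coordinates into a chart which is \emph{exactly the identity} on most of $U$ and covers most of $F$, see Proposition \ref{prop:chart}. In this chart the conductivities can be compared. The comparison first shows that the energy of the chart is bounded independently of $p$. Applied with a second, much nearer pole, it then yields the inequality for the mass.

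The paper is organized as follows. Section 2 collects facts on uniform domains and a weighted positive mass theorem. In Section 3 we construct the chart. In Section 4 we prove Theorem \ref{thm:main}, and in Section 5 we prove Theorem \ref{thm:sharp}.

\section{Preliminary}

We write $\bar g$ for the Euclidean metric, $a=\frac{4(n-1)}{n-2}$, $c_n=(n-2)|S^{n-1}|$ and $2^*=\frac{2n}{n-2}$. The notation $X\lesssim Y$ means $X\le CY$. For a Lipschitz function, $|\nabla f|$ is the pointwise Lipschitz constant.

\begin{definition}
A smooth metric $g_0=\bar g+h$ on $\R^n$ is AF of order $\tau>\frac{n-2}2$ if $|h|+|x||\partial h|+|x|^2|\partial^2h|=O(|x|^{-\tau})$ and $R_{g_0}\in L^1$.
\end{definition}

The linearized scalar curvature $R'(h)=\partial_i\partial_jh_{ij}-\Delta\tr h$ is then integrable, and the ADM mass is given by
\begin{equation}\label{eq:mass}
\int_{\R^n}R'(h)\,dx=2(n-1)|S^{n-1}|\,m=\tfrac12\,a\,c_n\,m .
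\end{equation}

For $q\ge0$ on $\R^n$ let $\cM q$ be the maximal function and $\cI q(x)=\int q(z)|x-z|^{1-n}dz$. We recall that $\|\cM q\|_2+\|\nabla\cI q\|_2\lesssim\|q\|_2$ and $\cM\cI q\lesssim\cI q$. If $q\in L^2\cap L^\infty$, then $\cI q$ is continuous and tends to zero at infinity. We use the Sobolev inequality also in its Lorentz form
\begin{equation}\label{eq:lorentz}
\int_0^\infty t\,|\{|w|>t\}|^{1-\frac2n}\,dt\lesssim\int|\nabla w|^2,\qquad w\in L^{2^*}(\R^n).
\end{equation}

\begin{lemma}\label{lem:uniform}
Let $U$ be an unbounded uniform domain and $d=\dist(\cdot,U)$. The following hold with constants depending only on $n$ and $C_0$.
\begin{enumerate}
\item For $x\in\overline U$ and $s>0$, the set $U\cap B(x,s)$ contains a ball of radius $s/C$. In particular $|\partial U|=0$.
\item Every $v$ with $\nabla v\in L^2(U)$ has an extension $\hat v$ to $\R^n$ with $\|\nabla\hat v\|_2\lesssim\|\nabla v\|_{L^2(U)}$.
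\item For $p\in U$, the image of $U\setminus\{p\}$ under the inversion at $p$ is uniform.
\item For a Borel function $q\ge0$ and $x,x'\in U$, there is a curve in $U$ from $x$ to $x'$, of length at most $C|x-x'|$, along which
\[
\int q\lesssim\min\big\{\cI q(x)+\cI q(x'),\ |x-x'|(\cM q(x)+\cM q(x'))\big\}.
\]
\item If $w\in W^{1,2}_{loc}(\R^n)$ vanishes on $U$, then $\int_{\R^n\setminus\overline U} w^2d^{-2}\lesssim\int|\nabla w|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), follow a curve from a point of $U$ near $x$ to a distant point. For (2) see \cite{Jo81,HK91}, and for (3) see \cite{Va88}. For (4), average over the curves $c(t)+\min\{t,\ell-t\}\xi/C_0$ with $|\xi|<\frac12$. The mean of $\int q$ is at most
\[
C\int_{B(x,C|x-x'|)}q(z)\big(|z-x|^{1-n}+|z-x'|^{1-n}\big)dz,
\]
which obeys both bounds. Finally, (1) and the Poincar\'e inequality on $B(x,2d(x))$ give $|w|\lesssim d\,\cM|\nabla w|$ almost everywhere, and (5) follows.
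\end{proof}

Let $(N,\gamma)$ be complete and connected, with a distinguished end $\{|y|\ge1\}\subset\R^n$ and arbitrary other ends. A \emph{test function} is a smooth function which is constant near infinity of the distinguished end and has compact support elsewhere. We use the following form of the positive mass theorem.

\begin{proposition}\label{prop:pmt}
Let $\rho>0$ be smooth on $N$, and suppose that $|\partial^j(\gamma-\bar g)|+|\partial^j(\rho-1)|=O(|y|^{\frac32-n-j})$ for all $j\ge0$. Put $S=R_\gamma-2\Delta\log\rho-|\nabla\log\rho|^2$. Then
\[
\inf\Big\{\int_N\rho\,(|\nabla f|^2+Sf^2):\ f\text{ a test function equal to $1$ at infinity}\Big\}\le0 .
\]
\end{proposition}

\begin{proof}
Suppose the infimum is $2\delta>0$. By homogeneity, the integral is at least $2\delta c^2$ for every test function with value $c$ at infinity.

Let $n\ge4$. On each compact set, $\int f^2$ is bounded by a multiple of $c^2+\int_N\rho|\nabla f|^2$. So there is a smooth $Q>0$, decaying rapidly with all derivatives, such that $\int\rho Qf^2\le\frac12\int\rho|\nabla f|^2+\delta c^2$. Hence
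\[
\int\rho|\nabla f|^2+\frac12\int\rho\Big(R_\gamma-2\Delta\log\rho-\frac{n+1}{n+2}|\nabla\log\rho|^2\Big)f^2\ge\int\rho Qf^2
\]
for all test functions. By the theorem of Brendle and Wang \cite[Theorem 1.5]{BW26}, this inequality implies $(n-1)\alpha+2\beta>0$, where $\alpha$ and $\beta$ are the coefficients of $|y|^{2-n}$ in the expansions of $\gamma$ and $\rho$. Here $\alpha=\beta=0$, a contradiction.

For $n=3$ we use Witten's argument, cf. \cite{BC05}. We may pass to the orientation cover, since a test function $f$ there descends as $(f^2+f^2\circ\sigma)^{1/2}$, with $\sigma$ the deck transformation, without increasing the integral. So $N$ is spin. Let $\psi$ be a spinor which is constant of length $c$ near infinity and has compact support elsewhere, and let $f=|\psi|\rho^{-1/2}$. The Lichnerowicz formula, Kato's inequality and integration by parts give
\[
4\int|\mathcal D\psi|^2\ge\int4|\nabla|\psi||^2+R_\gamma|\psi|^2=\int\rho\,(4|\nabla f|^2+Sf^2)\ge2\delta c^2+3\int\rho|\nabla f|^2 .
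\]
Applying this to cutoffs of an $L^2$ harmonic spinor $\xi$, we see by completeness that $|\xi|\rho^{-1/2}$ is constant, so $\xi=0$. Hence $\mathcal D(C_c^\infty)$ is dense in $L^2$, and $\int|\mathcal D\psi|^2$ can be made arbitrarily small with $c=1$. This is a contradiction.
\end{proof}

In particular, suppose that $R_\gamma\ge0$ and that $\gamma=\omega^{\frac4{n-2}}\bar g$ on the end, where $\omega=1+A|y|^{2-n}+O(|y|^{1-n})$ is harmonic. Then
\begin{equation}\label{eq:A}
A\ge0 .
\end{equation}
Otherwise, following Lohkamp \cite{Lo99}, we replace $\omega$ by a superharmonic smoothing of $\min\{\omega,1-\varepsilon\}$. The new metric is flat near infinity and its scalar curvature is nonnegative and somewhere positive, which contradicts Proposition \ref{prop:pmt} with $\rho=1$.

\section{Construction of almost flat charts}

\subsection{Area minimizing graphs asymptotic to hyperplanes}

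The next proposition adapts the Hessian estimate of \cite{WZ26} to manifolds with arbitrary ends. For a map $\Phi:N\to\R^n$ we write $P=(\langle\nabla\Phi_i,\nabla\Phi_j\rangle)_{ij}$.

\begin{proposition}\label{prop:hess}
Let $(N,\gamma)$, $\omega$ and $A$ be as in \eqref{eq:A}, and let $\mu>0$ satisfy $A+\int_{|y|\ge1}|\nabla\omega|^2\le\mu\le\mu_0(n)$. Then there are a smooth map $\Phi:N\to\R^n$ and a Lipschitz function $D:N\to[0,1]$ such that
\begin{enumerate}
\item away from the distinguished end, $\Phi$ is bounded and $D=1$ outside a compact set;
\item $\Phi-y$, $\partial(\Phi-y)$ and $D$ tend to zero as $|y|\to\infty$;
\item $|P-I|\le D/4$ on $\{D<1\}$, and $\int_{\{D<1\}}|\nabla D|^2+|\nabla^2\Phi|^2\le C(n)\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $\{|y|\ge\frac32\}$ we have $\omega-1=O(\sqrt\mu)$ with all derivatives. Replace $\omega$ by $\omega'=1+\chi(\omega-1)$, where $\chi=1$ for $|y|\le3$ and $\chi=0$ for $|y|\ge4$. The new metric $\gamma'$ has nonnegative scalar curvature off the annulus $\{3\le|y|\le4\}$. On the annulus $R_{\gamma'}dv_{\gamma'}=\vartheta\,dy$ with $\vartheta=-a\omega'\Delta\omega'$. Since the flux of $\omega$ is a multiple of $A$,
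\begin{equation}\label{eq:vartheta}
|\vartheta|\lesssim\sqrt\mu,\qquad\Big|\int\vartheta\,dy\Big|\lesssim\mu .
\end{equation}

Fix $i$ and put $v_\pm=s(y_i\pm K|y|^{\frac52-n})$. Choose $K=K(n)$ so large that $v_+>0$ for $4\le|y|\le5$ and that there is a number $c$ with $\max_{|y|=5}v_+<c<\min_{|y|=4}v_+$. As $|y|^{\frac52-n}$ is strictly superharmonic, $v_+$ is a supersolution of the minimal surface equation on $\{|y|\ge4\}$ if $s=s(n)>0$ is small. Replace $v_+$ by $\min\{c,v_+\}$ for $4\le|y|\le5$ and by $c$ on $N\setminus\{|y|\ge4\}$. This gives a supersolution on $N$, and $v_-$ gives a subsolution in the same way.

Exhaust $N$ by compact domains with a coordinate sphere as one boundary component, and change the metric near the other components so that they are strictly mean convex. Solve the minimal surface equation with boundary values $sy_i$ on the sphere and $0$ on the other components, see \cite{Sp07} and \cite[Section 3]{WZ26}. By the barriers and the interior gradient estimate \cite[Theorem 1.1]{Sp07}, a subsequence converges to a solution $u=u_i$ on $(N,\gamma')$. It is bounded away from the end, and interior estimates give
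\[
|\partial^j(u-sy_i)|\le C(n,j)|y|^{\frac52-n-j}\qquad\text{for }|y|\ge2 .
\]

The graph of $u$ is area minimizing in $N\times\R$, and its metric $\gamma_u=\gamma'+du^2$ is complete. Let $\mathrm{II}$ be its second fundamental form and $\rho=(1+s^2)^{1/2}(1+|\nabla u|^2)^{-1/2}$. The Gauss equation and the Jacobi equation for $\rho$ give the identity $R_{\gamma_u}-2\rho^{-1}\Delta_{\gamma_u}\rho=R_{\gamma'}+|\mathrm{II}|^2$ of Schoen and Yau \cite{SY81}. Hence $S\ge R_{\gamma'}+|\mathrm{II}|^2$. Also, $\rho\,dv_{\gamma_u}$ is a constant multiple of $dv_{\gamma'}$. After a linear change of coordinates Proposition \ref{prop:pmt} applies to $(\gamma_u,\rho)$, and yields a test function $f=f_i$, equal to $1$ at infinity, with
\[
J:=\int_N\big(|\nabla f|^2_{\gamma_u}+|\mathrm{II}|^2f^2\big)dv_{\gamma'}\le\mu-\int\vartheta f^2dy .
\]
By Hardy's inequality on $\{|y|\ge2\}$, the integral of $(f-1)^2$ over the annulus is at most $CJ$. So \eqref{eq:vartheta} gives $J\lesssim\mu+\sqrt\mu(\sqrt J+J)$, and $J\lesssim\mu$ if $\mu_0$ is small.

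Now let $\Phi=s^{-1}(u_1,\dots,u_n)$ and $D=\min\{1,\,4|P-I|+4\sum_i|1-f_i|\}$. On $\{D<1\}$ we have $f_i\ge\frac34$ and $|\nabla u_i|\lesssim1$. Hence $|\nabla D|^2+|\nabla^2\Phi|^2$ is bounded there by the integrands of $J$ and by the term $|\nabla\omega|^2+|\nabla\omega'|^2$, which accounts for the change from $\gamma'$ to $\gamma$ on the end. The conclusion follows.
\end{proof}

\subsection{Blowing up a distant point}\label{sec:blowup}

From here to the end of Section \ref{sec:ineq} we work under the following assumption, which is slightly weaker than that of Theorem \ref{thm:main}.

\medskip
\noindent\textbf{(H)} \emph{The set $F$ is thin, and $U=\R^n\setminus F$ is embedded in a complete connected manifold $(M^n,g)$ with $R_g\ge0$. On $U$ the metric $g$ is uniformly equivalent to $\bar g$, has bounded first derivatives, and equals the AF metric $g_0=\bar g+h$ outside a ball $B_L$.}
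\medskip

We put $X=M\setminus U$ and $d=\dist(\cdot,U)$, and we may assume $0\in F$. By \eqref{eq:thin}, $d(x)=o(|x|)$. A bounded subset of $M$ meets $U$ in a bounded subset of $\R^n$; otherwise, by Lemma \ref{lem:uniform}(1), some bounded subset of $M$ would contain infinitely many disjoint balls of a fixed volume. We fix a smooth function $V$ with compact support in $M$ and $0\le V\le R_g$.

By Lemma \ref{lem:uniform}(1) there is $\kappa\in(0,\frac1{10})$ such that $B(p,5\lambda)\subset U$, where $r=|p|$ and $\lambda=\kappa r$, for points $p$ with $r$ arbitrarily large. We call these points \emph{poles}. On $F$ the quantities $|x-p|$ and $r+|x|$ are comparable. All constants below are independent of $p$, and $o(1)$ refers to $r\to\infty$.

Let $\chi_p$ be a standard cutoff, equal to $1$ on $B(p,2\lambda)$ and to $0$ outside $B(p,3\lambda)$, and let $h_p=(1-\chi_p)h$. Let $g_p$ be the metric on $M$ which equals $\bar g+h_p$ on $B(p,3\lambda)$ and $g$ elsewhere. Then $\sigma=R_{g_p}-(1-\chi_p)R_g$ is supported in $\{2\lambda\le|x-p|\le3\lambda\}$, and $\sigma=O(r^{-\tau-2})$. By Lemma \ref{lem:uniform}(2), $\|w\|_{L^{2^*}(U)}\lesssim\|\nabla w\|_{L^2(U)}$ for $w\in C^\infty_c(M)$. So for large $r$ the operator
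\[
\cL=-\Delta_{g_p}+a^{-1}(V+\sigma)
\]
is coercive. Let $G$ be its minimal positive Green's function with pole $p$, normalized so that $v=G-G_0$ is smooth at $p$, where $G_0=|x-p|^{2-n}$. Then $v\in L^{2^*}(U)$. We let $\hat v\in L^{2^*}(\R^n)$ be its extension, and set
\[
A=v(p),\qquad E=\int_U|\nabla v|^2dx,\qquad\mu=A+E+r^{4-2n}.
\]

We use the coordinates $y=(x-p)/|x-p|^2$, in which the Euclidean metric is $G_0^{\frac4{n-2}}\bar g$ and $G_0=|y|^{n-2}$. We write $|\cdot|_*$ for the measure $dy=|x-p|^{-2n}dx$, and note that
\begin{equation}\label{eq:kelvin}
|\nabla_yw|^2dy=|\nabla w|^2G_0^2\,dx,\qquad|\nabla G_0|^2dx=(n-2)^2|y|^{-2}dy .
\end{equation}
The function $\hat\omega=1+\hat v/G_0$ extends $\omega=G/G_0$. It is one plus the Kelvin transform of $\hat v$, so $\int|\nabla_y\hat\omega|^2dy=\int|\nabla\hat v|^2dx\lesssim E$.

Choose a smooth $\beta\ge|\sigma|/a$ supported in $\{\lambda<|x-p|<4\lambda\}$ and let $\varphi=1+\cL^{-1}\beta$. Then $\varphi\ge1$ and $\cL\varphi\ge0$. As $R_{g_p}\ge V+\sigma$, the metric
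\[
\gamma_\varepsilon=(G+\varepsilon\varphi)^{\frac4{n-2}}g_p\qquad\text{on }N=M\setminus\{p\}
\]
is complete with nonnegative scalar curvature for each $\varepsilon>0$. It is harmonically flat on $\{|y|\ge1/\lambda\}$. Applying \eqref{eq:A} and letting $\varepsilon\to0$, we obtain $A\ge0$.

For a metric $g'$ written in the coordinates $x$, we call $\sqrt{\det g'}\,(g')^{-1}$ its \emph{conductivity}. Let $\ba_0$ be the conductivity of $\bar g+h_p$ on $\R^n$.

\begin{lemma}\label{lem:basic}
For some $c>0$,
\begin{multline}\label{eq:basic}
c_nA+cE+\int_X|\nabla G|^2+\frac1a\int_MVG^2\\
\le\Big(\frac{c_nm}2+o(1)\Big)r^{4-2n}+\int_F\big(\ba_0(\nabla G_0,\nabla G_0)+2\nabla G_0\cdot\nabla\hat v\big)dx .
\end{multline}
\end{lemma}

\begin{proof}
Since $G$ is the limit of the Dirichlet Green's functions of an exhaustion,
\[
c_nA=\lim_{s\to0}\Big(\int_{M\setminus B(p,s)}\big(|\nabla G|^2+a^{-1}(V+\sigma)G^2\big)-\int_{\R^n\setminus B(p,s)}|\nabla G_0|^2\Big).
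\]
We also have $c_nA=\int_{\R^n}\nabla G_0\cdot\nabla\hat v$. Subtract twice the second identity from the first. With $\ba$ the conductivity of $g_p$ on $U$, we get
\begin{multline*}
c_nA+\int_U\ba(\nabla v,\nabla v)+\int_X|\nabla G|^2+\frac1a\int VG^2\\
=\int_F\big(|\nabla G_0|^2+2\nabla G_0\cdot\nabla\hat v\big)-\int_U(\ba-I)(\nabla G_0,\nabla G_0+2\nabla v)-\frac1a\int\sigma G^2 .
\end{multline*}
Here $\ba=\ba_0$ outside $B_L$, and $\int_{B_L}|\nabla G_0|^2=O(r^{2-2n})$. Since $\tau>\frac{n-2}2$,
\begin{equation}\label{eq:quad}
\int_{\R^n}|h_p|^2|\nabla G_0|^2+r^2\int\sigma^2G_0^2=o(r^{4-2n}).
\end{equation}
So the terms $(\ba-I)(\nabla G_0,\nabla v)$, $\sigma G_0v$ and $\sigma v^2$ can be absorbed into the second term on the left, at the cost of $o(r^{4-2n})$. It remains to evaluate
\[
\Lambda=-\int_{\R^n}(\ba_0-I)(\nabla G_0,\nabla G_0)\,dx-\frac1a\int\sigma G_0^2\,dx .
\]
We have $\ba_0-I=\frac12(\tr h_p)I-h_p+O(|h_p|^2)$, and a direct calculation gives
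\[
\nabla^2(G_0^2)-\Delta(G_0^2)\,\bar g=a\big(dG_0\otimes dG_0-\tfrac12|\nabla G_0|^2\bar g\big).
\]
Integrating by parts,
\[
a\Lambda=\int G_0^2\big(R'(h_p)-\sigma\big)+o(r^{4-2n})=\int(1-\chi_p)G_0^2R'(h)+o(r^{4-2n}).
\]
The function $r^{2n-4}(1-\chi_p)G_0^2$ is bounded and tends to $1$ pointwise. Now use \eqref{eq:mass}.
\end{proof}

By \eqref{eq:thin}, $\int_F|\nabla G_0|^2=o(r^{2-n})$. So Lemma \ref{lem:basic} gives the rough bound
\begin{equation}\label{eq:rough}
\mu=o(r^{2-n}).
\end{equation}
By interior estimates it follows that $v=o(r^{2-n})$ on $B(p,4\lambda)$. Let $G^*$ be the maximum of $G$ on $\partial B(p,4\lambda)$. Then $G^*\lesssim r^{2-n}$, $G>G^*$ on $B(p,\lambda)$, and $G\le G^*$ on $M\setminus B(p,4\lambda)$ by the maximum principle. After truncating the extension we may assume $|\hat v|\lesssim r^{2-n}$ everywhere.

\begin{lemma}\label{lem:hess}
For large $r$, the conclusions of Proposition \ref{prop:hess} hold for $\gamma=G^{\frac4{n-2}}g_p$ on $N$.
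\end{lemma}

\begin{proof}
By \eqref{eq:rough}, Proposition \ref{prop:hess} applies, after scaling, to $\gamma_\varepsilon$ for small $\varepsilon$. We have $\gamma_\varepsilon=(1+t)^{\frac4{n-2}}\gamma$ with $t=\varepsilon\varphi/G$. We claim that $\int_{\{t<1\}}|\nabla t|^2_\gamma dv_\gamma\to0$ as $\varepsilon\to0$, with $p$ fixed. Testing the equation of $G$ with $\min\{G,s\}$ gives $\int_{\{G<s\}}|\nabla G|^2=O(s)$ for small $s$. So the term $\varepsilon/G$ contributes at most $\varepsilon^2\int_{\{G>\varepsilon\}}G^{-2}|\nabla G|^2=O(\varepsilon)$. The function $\varphi-1$ has finite energy, is bounded near $p$, and is at most a multiple of $G$. So the term $\varepsilon(\varphi-1)/G$ contributes $O(\varepsilon^2)$. This proves the claim. Now keep $\Phi$ and replace $D$ by $\min\{1,D+Ct\}$. Where this is less than $1$, the two Hessians of $\Phi$ differ by $O(|\nabla t|)$ and the two matrices $P$ by $O(t)$.
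\end{proof}

\subsection{The chart}

Suppose that $\cO\subset\R^n$ is open and $e:\cO\to M$ is a locally bi-Lipschitz embedding which is the identity on $U\cap\cO$. A point of $F$ may be sent into $U$, and we denote the set of such points by
\[
\cB_1=\{x\in F\cap\cO:\ e(x)\in U\}.
\]
Since $e$ is injective, $e(\cB_1)\subset U\setminus\cO$.

\begin{proposition}\label{prop:chart}
For every pole $p$ with $r$ large there are $\cO\subset\R^n\setminus\{p\}$ and $e$ as above, and a continuous $\eta\in W^{1,2}_{loc}(\R^n\setminus\{p\})$ with $0\le\eta\le1$, whose support is bounded and contained in $\cO$. With
\[
\omega_1=\frac{G\circ e}{G_0},\qquad k=e^*g_p-(\bar g+h_p),\qquad\Theta=\mu+\int_\cO|\nabla_y\log\omega_1|^2dy,
\]
the number $\Theta$ is finite and the following hold.
\begin{enumerate}
\item On $\cO$, the metric $e^*\gamma$ is uniformly equivalent to $G_0^{\frac4{n-2}}\bar g$. On $U\cap\cO$ and on $\supp\eta$ we have $\frac12\le\omega_1\le2$.
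\item $|\R^n\setminus\cO|_*+|\cB_1|_*\lesssim\mu^{\frac n{n-2}}$ and $|\{\eta<1\}|_*\lesssim\Theta^{\frac n{n-2}}$.
\item $\int|\nabla\eta|^2G_0^2\,dx+\int_F\eta^2|k|^2d^{-2}G_0^2\,dx\lesssim\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the coordinates $y$, and write $\tilde U$ for the image of $U\setminus\{p\}$. It is uniform by Lemma \ref{lem:uniform}(3). On $\tilde U$ we have $\gamma=\omega^{\frac4{n-2}}\tilde g$, where $\tilde g=G_0^{\frac4{n-2}}g_p$ is uniformly equivalent to the Euclidean metric and
\begin{equation}\label{eq:gtilde}
\int|\partial_y\tilde g|^2dy\lesssim\int G_0^2\Big(|\partial g_p|^2+\frac{|g_p-\bar g|^2}{|x-p|^2}\Big)dx\lesssim r^{4-2n}.
\end{equation}
The same bound holds on $\R^n$ for $\tilde g_0=G_0^{\frac4{n-2}}(\bar g+h_p)$. Let $\Phi$ and $D$ be given by Lemma \ref{lem:hess}. We fix a small $\delta>0$ independent of $p$; constants in bounds of the form $C\delta$ do not depend on $\delta$.

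\smallskip
\textbf{Step 1: extending $\Phi$ from $\tilde U$ across $F$.} Let
\[
q_1=|\nabla D|+|\nabla^2\Phi|+|\partial\omega|+|\partial\tilde g|\qquad\text{on }\tilde U\cap\{D<1\}\cap\{\tfrac12<\omega<2\},
\]
and $q_1=0$ elsewhere. Then $\|q_1\|_2^2\lesssim\mu$. Also $q_1$ is bounded, since away from the distinguished end $\{D<1\}$ is relatively compact. On the set above, $|\partial^2\Phi|\lesssim q_1$.

Let $K=\{y\in\tilde U:\cI q_1(y)\le\delta\}$. By Lemma \ref{lem:uniform}(4), any two points of $K$ are joined by a curve in $\tilde U$ with $\int q_1\le C\delta$. If $D$, $|\omega-1|$ and $|\partial\Phi-I|$ are at most $C\delta$ at one end of such a curve, then by continuity they remain of order $\delta$ along it. Taking one endpoint near infinity, we see that these quantities are at most $C\delta$ on $K$. Put $\ell_y(z)=\Phi(y)+\partial\Phi(y)(z-y)$. Integrating along the curves, we get for $y,y'\in K$
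\begin{equation}\label{eq:jet}
|\partial\Phi(y')-\partial\Phi(y)|+\frac{|\Phi(y')-\ell_y(y')|}{|y'-y|}\le C\min\big\{\delta,\ |y'-y|(\cM q_1(y)+\cM q_1(y'))\big\}.
\end{equation}

We apply Whitney's construction \cite[Chapter VI]{St70}. For each Whitney cube $Q$ of $\R^n\setminus\overline K$, choose $y_Q\in K\cap C'Q$ at which $\cM q_1$ is at most twice its infimum over $K\cap C'Q$. Here $C'$ is a large constant. Let $T=\Phi$ on $K$, and $T=\sum\chi_Q\ell_{y_Q}$ off $\overline K$, with $\{\chi_Q\}$ the usual partition of unity. By \eqref{eq:jet}, $T$ extends to a $C^{1,1}$ map with $|\partial T-I|\le C\delta$. So $T$ is a bi-Lipschitz homeomorphism of $\R^n$. Moreover $|\partial^2T|\lesssim\cM q_1$ almost everywhere on $\overline K$, and on $Q$ it is bounded by the values $\cM q_1(y_{Q'})$ for the cubes $Q'$ touching $Q$.

Suppose that $z\in Q$ and $\cI q_1(z)<\delta/C_1$. A ball around $z$ of radius comparable to the size of $Q$ contains a ball of comparable radius lying in $\tilde U$. As $\cM\cI q_1\lesssim\cI q_1$, half of the latter ball lies in $K$ if $C_1$ is large. Hence $\cM q_1(y_{Q'})\lesssim\cM\cM q_1(z)$. We conclude that
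\begin{equation}\label{eq:T}
|\partial^2T|\lesssim\cM\cM q_1\qquad\text{a.e. on }\{\cI q_1<\delta/C_1\}.
\end{equation}

\smallskip
\textbf{Step 2: inverting $\Phi$.} Near the closure of $\{D<1\}$ the map $\Phi$ is a local diffeomorphism, and it has bounded multiplicity on this set. Define
\[
q_2(z)=\Big(\sum_{\xi\in\Phi^{-1}(z),\ D(\xi)<1}\big(|\nabla D|^2+|\nabla^2\Phi|^2\big)(\xi)\Big)^{1/2}.
\]
Then $q_2$ is bounded, and $\|q_2\|_2^2\lesssim\mu$ by the area formula. If $\cI q_2(z)<\delta$, there is a ray from $z$ along which $\int q_2\le C\delta$. Along any lift of this ray to $\{D<1\}$, the function $D$ varies by at most $C\delta$. By Proposition \ref{prop:hess}(1), a lift can be continued as long as $D$ stays below $1$. Distant points of the ray have exactly one preimage, and there $D$ is small. Lifting backwards, we find a preimage $s(z)$ of $z$ with $D\le C\delta$. It is the only preimage with $D\le\frac12$, because from any such preimage the ray can be lifted forwards, and the two lifts agree far out. By this uniqueness, $s$ is a smooth embedding of the open set $\{\cI q_2<\delta\}$ into $N$.

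Now set
\[
\cO=\{\cI q_1<\delta/C_1\}\cap T^{-1}\{\cI q_2<\delta\},\qquad e=s\circ T,
\]
and discard the point $y=0$ when returning to the coordinates $x$. If $y\in\tilde U\cap\cO$, then $y\in K$, so $\Phi(y)=T(y)$ and $D(y)\le\frac12$. Hence $e(y)=y$. We have $e^*\gamma=\partial T^{t}(P\circ e)^{-1}\partial T$. So $e^*\gamma$ is within $C\delta$ of the Euclidean metric, and by \eqref{eq:T},
\begin{equation}\label{eq:egamma}
\int_\cO|\partial(e^*\gamma)|^2dy\lesssim\mu .
\end{equation}
The Sobolev inequality gives $|\R^n\setminus\cO|_*\lesssim\mu^{\frac n{n-2}}$. Applied to $\hat\omega-1$, it also gives
\[
|\cB_1|_*\lesssim\operatorname{vol}_\gamma(U\setminus\cO)\lesssim\int_{\tilde U\setminus\cO}\omega^{2^*}dy\lesssim\mu^{\frac n{n-2}}.
\]

\smallskip
\textbf{Step 3: the cutoff.} On bounded subsets of $\cO$ the function $\log(G\circ e)$ and its gradient are bounded, and $\omega_1=\omega$ near infinity. Since $|y|^{-1}\in L^2_{loc}$, the number $\Theta$ is finite. Let $\zeta\ge0$ be a fixed smooth function of $x$ which equals $1$ on $B_L$ and has compact support. Define
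\[
\theta=\min\big\{\delta,\ C_1\cI q_1+(\cI q_2)\circ T+|\log\omega_1|+\zeta\big\}\quad\text{on }\cO,
\]
and $\theta=\delta$ elsewhere. Then $\theta$ is continuous, equals $\delta$ near $y=0$, tends to zero as $|y|\to\infty$, and satisfies $\int|\nabla\theta|^2dy\lesssim\Theta$. Let $\eta$ be a smooth function of $\theta$ which is $1$ for $\theta\le\delta/4$ and $0$ for $\theta\ge\delta/2$. This gives (1), (2) and the first part of (3).

Finally, consider $\tilde k=G_0^{\frac4{n-2}}k=\omega_1^{-\frac4{n-2}}e^*\gamma-\tilde g_0$. On $\supp\eta$ it is bounded, and $\eta\tilde k$ vanishes on $\tilde U$. By \eqref{eq:gtilde} and \eqref{eq:egamma}, $\int|\nabla(\eta\tilde k)|^2dy\lesssim\Theta$. Since $d(x)=o(|x-p|)$ on $F$, the distance from $y$ to $\tilde U$ is comparable to $d(x)|x-p|^{-2}$. So Lemma \ref{lem:uniform}(5) gives the second part of (3).
\end{proof}

\section{On the positive mass theorem}

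\subsection{Comparison of conductivities}

In the next lemma the chart need not come from the same pole as the Green's function.

\begin{lemma}\label{lem:compare}
Let $p$ be a pole with $r$ large. Let $e:\cO\to M$ be a locally bi-Lipschitz embedding which is the identity on $U\cap\cO$. Let $\eta$ be a continuous $W^{1,2}_{loc}$ function on $\R^n\setminus B(p,4\lambda)$ with $0\le\eta\le1$, whose support is bounded and lies in $\cO$. Suppose that $e^*g$ is uniformly equivalent to $\bar g$ on $\supp\eta$. Put $\cB=\cB_1\cup(F\cap\{\eta<1\})$, $v_1=\min\{G,G^*\}\circ e-G_0$, and
\begin{gather*}
b_0=\int_\cB|\nabla G_0|^2,\qquad b_1=\int_{U\setminus(\cO\cup B(p,\lambda))}|\nabla G_0|^2,\\
\Gamma=\int_{F\setminus\cB}|\nabla v_1|^2+\int_{X\setminus e(F\setminus\cB)}|\nabla G|^2 .
\end{gather*}
Then, with $k=e^*g-g_0$ on $F\setminus\cB$,
\begin{multline}\label{eq:compare}
c_nA+c(E+\Gamma)+\frac1a\int VG^2\le\Big(\frac{c_nm}2+o(1)\Big)r^{4-2n}\\
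+C\Big(b_0+\sqrt{b_0b_1}+\int_{F\setminus\cB}|k||\nabla G_0|^2+\int_\cB|\hat v-v_1||\nabla\eta||\nabla G_0|\Big).
\end{multline}
The constants and the term $o(1)$ depend on the chart only through the constant of uniform equivalence.
\end{lemma}

\begin{proof}
On $F\setminus\cB$ the map $e$ takes values in $X$, so $G\circ e=G_0+v_1$. Let $\mathbf b$ be the conductivity of $e^*g$. As $k$ is bounded and $|\mathbf b-\ba_0|\lesssim|k|$, we have there
\[
\mathbf b(\nabla(G\circ e),\nabla(G\circ e))\ge\ba_0(\nabla G_0,\nabla G_0)+2\nabla G_0\cdot\nabla v_1+c|\nabla v_1|^2-C(|k|+|h_p|^2)|\nabla G_0|^2 .
\]
Using \eqref{eq:quad}, we find that the last integral in \eqref{eq:basic}, minus $\int_X|\nabla G|^2$, is at most
\[
-c\Gamma+Cb_0+C\sqrt{b_0E}+C\int_{F\setminus\cB}|k||\nabla G_0|^2+o(r^{4-2n})+2\int_{F\setminus\cB}\nabla G_0\cdot\nabla(\hat v-v_1).
\]
The function $\eta(\hat v-v_1)$ vanishes on $U\setminus B(p,4\lambda)$. Extended by zero, it lies in $W^{1,2}(\R^n)$, has bounded support, and vanishes near $p$. Since $G_0$ is harmonic away from $p$,
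\[
\int_{F\setminus\cB}\nabla G_0\cdot\nabla(\hat v-v_1)=-\int_\cB\eta\nabla G_0\cdot\nabla(\hat v-v_1)-\int_\cB(\hat v-v_1)\nabla\eta\cdot\nabla G_0 .
\]
Now $e$ maps $(\cB\cap\cO)\setminus\cB_1$ into $X\setminus e(F\setminus\cB)$ and maps $\cB_1$ into $U\setminus\cO$, while $\min\{G,G^*\}$ is constant on $B(p,\lambda)$. Therefore $\int_\cB\eta|\nabla v_1|^2\lesssim b_0+\Gamma+E+b_1$, and the first integral on the right is at most $C\sqrt{b_0}\,(b_0+\Gamma+E+b_1)^{1/2}$. We insert these bounds into \eqref{eq:basic} and absorb the terms containing $E$ and $\Gamma$.
\end{proof}

\subsection{The energy of the chart is bounded}

For any measurable set $\mathcal S$, \eqref{eq:kelvin} gives $\int_{\mathcal S}|\nabla G_0|^2\lesssim|\mathcal S|_*^{1-2/n}$. On $F$ this estimate improves. By the first condition in \eqref{eq:thin}, $|F\cap\{|y|<t\}|_*\le o(1)t^n$ uniformly in $t>0$. So for $\mathcal S\subset F$ we have $\int_{\mathcal S}|y|^{-2}dy\le o(1)t^{n-2}+t^{-2}|\mathcal S|_*$. Optimizing in $t$, and then using \eqref{eq:lorentz}, we obtain
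\begin{equation}\label{eq:hardy}
\int_{\mathcal S}|\nabla G_0|^2dx\le o(1)|\mathcal S|_*^{1-\frac2n},\qquad\int_Fw^2|\nabla G_0|^2dx\le o(1)\int|\nabla_yw|^2dy
\end{equation}
for $\mathcal S\subset F$ and $w\in L^{2^*}(dy)$. The second condition in \eqref{eq:thin} gives, by summing over dyadic annuli,
\begin{equation}\label{eq:r4}
\int_Fd^2(r+|x|)^{-2n}dx\lesssim r^{4-2n}.
\end{equation}

\begin{proposition}\label{prop:bounded}
The charts of Proposition \ref{prop:chart} satisfy $\Theta\lesssim r^{4-2n}$ for large $r$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:compare} to the chart of the same pole $p$. By Proposition \ref{prop:chart}(2) and \eqref{eq:hardy},
\[
b_0\le o(1)\Theta,\qquad b_1\le\int_{U\setminus\cO}|\nabla G_0|^2\lesssim\mu .
\]
By Proposition \ref{prop:chart}(3), \eqref{eq:r4} and the Cauchy--Schwarz inequality,
\[
\int_{F\setminus\cB}|k||\nabla G_0|^2\lesssim\Theta^{\frac12}\Big(\int_Fd^2|x-p|^{-2n}\Big)^{\frac12}\lesssim r^{2-n}\Theta^{\frac12}.
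\]
On $\supp\eta$ we have $|\hat v-v_1|\lesssim G_0(1+|\hat\omega-1|)$. So by \eqref{eq:hardy} the last term in \eqref{eq:compare} is at most $C\Theta^{1/2}(b_0+o(1)E)^{1/2}\le o(1)\Theta$. As $A\ge0$, we conclude that
\begin{equation}\label{eq:muGamma}
\mu+\Gamma\lesssim r^{4-2n}+r^{2-n}\Theta^{\frac12}+o(1)\Theta .
\end{equation}

Next we estimate $\int_\cO|\nabla_y\log\omega_1|^2dy$ on three sets. On $U\cap\cO$ we have $\omega_1=\omega\ge\frac12$, so the integral is at most $CE$. On $F\setminus\cB$ we have $\omega_1\ge\frac12$ and $\omega_1-1=v_1/G_0$. By \eqref{eq:kelvin}, and \eqref{eq:hardy} with $w=\eta(\omega_1-1)$, the integral is at most
\[
C\int_{F\setminus\cB}\big(|\nabla v_1|^2+(\omega_1-1)^2|\nabla G_0|^2\big)dx\lesssim\Gamma+o(1)\Theta .
\]
On $\cB\cap\cO$ we write $\log\omega_1=\log(G\circ e)-\log G_0$. Note that $|\nabla\log G|^2_\gamma dv_\gamma=|\nabla G|^2_{g_p}dv_{g_p}$. So by Proposition \ref{prop:chart}(1) the integral is at most
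\[
Cb_0+C\int_{e(\cB\cap\cO)}|\nabla G|^2\lesssim b_0+\Gamma+E+\int_{U\setminus\cO}|\nabla G_0|^2\lesssim\mu+\Gamma+o(1)\Theta .
\]
Thus $\Theta\lesssim\mu+\Gamma+o(1)\Theta$. Since $\Theta$ is finite, the conclusion follows from \eqref{eq:muGamma}.
\end{proof}

\subsection{The mass inequality}\label{sec:ineq}

\begin{proposition}\label{prop:ineq}
Assume \textup{(H)}. Then $m\ge0$, and $m>0$ if $R_g$ is positive somewhere.
\end{proposition}

\begin{proof}
Take poles $p_j\to\infty$, with charts $(\cO_j,e_j,\eta_j)$ and associated $\cB_{1,j}$ and $k_j$, and let $\lambda_j=\kappa|p_j|$. On $B_{2\lambda_j}$ the distance to $p_j$ is comparable to $|p_j|$. So Propositions \ref{prop:chart} and \ref{prop:bounded} give, with $C$ independent of $j$,
\begin{gather}
\big|B_{2\lambda_j}\cap(\{\eta_j<1\}\cup\cB_{1,j})\big|\le C,\label{eq:bounded1}\\
\int_{B_{2\lambda_j}}|\nabla\eta_j|^2+\int_{F\cap B_{2\lambda_j}}\eta_j^2|k_j|^2d^{-2}\le C.\label{eq:bounded2}
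\end{gather}
After passing to a subsequence, the functions $\mathbf 1_{F\cap B_{2\lambda_j}}\eta_j|k_j|/d$ converge weakly to some $q\in L^2(\R^n)$.

Now fix a pole $p$, and let $G$, $G_0$ and $A$ refer to $p$. We apply Lemma \ref{lem:compare} with the embedding $e_j$ and the cutoff $\eta=\xi_j\eta_j$, where $\xi_j=1$ on $B_{\lambda_j}$, $\xi_j=0$ outside $B_{2\lambda_j}$, and $|\nabla\xi_j|\lesssim1/\lambda_j$. Below, $\varepsilon_j$ denotes a quantity tending to zero as $j\to\infty$ with $p$ fixed. Since $|\nabla G_0|\lesssim r^{1-n}$ outside $B(p,\lambda)$, \eqref{eq:bounded1} gives
\[
b_0+b_1\lesssim r^{2-2n}+\varepsilon_j .
\]
We have $|\hat v-v_1|\lesssim r^{2-n}$ on $F\cap\cO_j$. By \eqref{eq:bounded1}, \eqref{eq:bounded2} and \eqref{eq:thin}, the last term in \eqref{eq:compare} is therefore at most
\[
Cr^{3-2n}\int_{B_{2\lambda_j}}|\nabla\eta_j|+Cr^{2-n}\lambda_j^{-n}|F\cap B_{2\lambda_j}|\lesssim r^{3-2n}+\varepsilon_j .
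\]
Let $\psi_r=r^{2n-4}d\,(r+|x|)^{2-2n}$. By \eqref{eq:r4}, $\psi_r$ is bounded in $L^2(\R^n)$. Letting $j\to\infty$ in \eqref{eq:compare}, we obtain
\[
r^{2n-4}\Big(c_nA+\frac1a\int VG^2\Big)\le\frac{c_nm}2+o(1)+C\int q\,\psi_r .
\]
As $r\to\infty$, $\psi_r$ tends to zero locally uniformly, and hence weakly in $L^2$. Since $A\ge0$, we arrive at
\begin{equation}\label{eq:final}
\frac{c_nm}2\ge\frac1a\limsup_{r\to\infty}\ r^{2n-4}\int VG^2\ge0 .
\end{equation}

If $R_g\not\equiv0$, we may take $V\not\equiv0$. By Proposition \ref{prop:bounded}, $E\lesssim r^{4-2n}$. By the Sobolev inequality, the set $\{x\in U:|v|\ge\frac14r^{2-n}\}$ has measure bounded independently of $p$. So $G\ge\frac14r^{2-n}$ at some point of a fixed bounded subset of $U$. The Harnack inequality on a fixed compact subset of $M$ gives $G\ge cr^{2-n}$ on $\supp V$. Hence $m>0$ by \eqref{eq:final}.
\end{proof}

\subsection{Rigidity}

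The usual conformal argument for rigidity would change the metric near $F$ in an uncontrolled way, so we use compactly supported deformations instead. The next lemma combines the idea of local scalar curvature deformation \cite{Co00} with the triviality of complete static metrics \cite{An00,Ca10}.

\begin{lemma}\label{lem:ricci}
Let $(M,g)$ be complete, connected and noncompact with $R_g\ge0$. Suppose that every metric with nonnegative scalar curvature which equals $g$ outside a compact set is scalar-flat. Then $\Ric_g=0$.
\end{lemma}

\begin{proof}
By hypothesis $R_g=0$. Let $R_g'$ be the linearized scalar curvature, with adjoint $L^*\phi=\nabla^2\phi-(\Delta\phi)g-\phi\Ric$. Let $\Omega'\Subset\Omega$ be smooth bounded connected domains. Let $\mathcal H$ be the set of positive harmonic functions on $\Omega$ which equal $1$ at a base point. It is convex, and compact in $C^\infty_{loc}$. We claim that some $\phi\in\mathcal H$ satisfies $L^*\phi=0$ on $\Omega'$.

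If not, we separate $L^*\mathcal H$ from $0$ in $L^2(\Omega')$. This gives a smooth symmetric tensor $k$ with compact support in $\Omega'$ such that $\int\phi R_g'(k)>0$ for all $\phi\in\mathcal H$. Take $\zeta\in C_c^\infty(\Omega)$ with $\zeta\ge0$ and $\zeta=1$ on $\supp k$. For small $\delta>0$, the function $\xi=R'_g(k)-\delta\zeta$ still has $\int\phi\xi>0$ for all $\phi\in\mathcal H$. Solve $-a\Delta w=\xi$ in $\Omega$ with $w=0$ on $\partial\Omega$. Poisson kernels are multiples of elements of $\mathcal H$, so the inward normal derivative of $w$ is positive on $\partial\Omega$. Subtract a small constant from $w$ and, near $\partial\Omega$, replace the result by a convex smoothing of its positive part. We obtain $\tilde w\in C^\infty_c(\Omega)$ with $a\Delta\tilde w+R'_g(k)\ge\delta\zeta$. For small $t>0$, the metric $(1-t\tilde w)^{\frac4{n-2}}(g+tk)$ has positive scalar curvature on $\supp k$, and nonnegative scalar curvature elsewhere. This contradicts the hypothesis and proves the claim.

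By exhaustion we get $\phi>0$ on $M$ with $\Delta\phi=0$ and $\nabla^2\phi=\phi\Ric$. Then $g+\phi^2d\theta^2$ is a complete Ricci-flat metric on $M\times S^1$, for which $\log\phi$ is harmonic. The Bochner formula gives $\Delta u\ge2u^2$ for $u=|\nabla\log\phi|^2$. By the maximum principle of Cheng and Yau \cite{CY75}, $u=0$. So $\phi$ is constant and $\Ric_g=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:ineq} gives $m\ge0$. Suppose $m=0$. Every metric with nonnegative scalar curvature which equals $g$ outside a compact set satisfies (H) with the same $g_0$, so it is scalar-flat by Proposition \ref{prop:ineq}. By Lemma \ref{lem:ricci}, $\Ric_g=0$.

Let $u$ be the distance in $M$ from a fixed point. Since $U$ is uniform, $u|_U$ is Lipschitz for the Euclidean distance, and we extend it to a Lipschitz function on $\R^n$. On $U$ we have $|\nabla u|\le1+o(1)$ at infinity, and $F$ has density zero. Hence every blow-down of $u$ is $1$-Lipschitz, and $u(x)\le(1+o(1))|x|$. So the geodesic ball of radius $(1+o(1))s$ contains $U\cap B_s$, which has volume $(1-o(1))|B_s|$. By the Bishop--Gromov theorem, $M$ is isometric to $\R^n$.
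\end{proof}

\section{Optimality of the exponent}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $l=n-k\ge2$. The complement of $F_{k,\alpha}$ is uniform. Indeed, given two points at distance $s$, move both away from $\R^k$ by a large multiple of $s$. Along the way the distance to $F_{k,\alpha}$ grows linearly. Since $l\ge2$, the new points are joined by a curve of length at most $Cs$ which stays at distance $s$ from $F_{k,\alpha}$. The two quantities in \eqref{eq:thin} grow like $r^{k+\alpha l}$ and $r^{k+\alpha(l+2)}$, which proves the first assertion.

Now suppose that $k+\alpha(l+2)>4$. Fix $\nu>0$ with
\[
3\nu\le k+\alpha(l+2)-4,\qquad\nu\le1-\alpha,\qquad2\nu\le n-3+\alpha .
\]
For a large $L$ let $t=(1+|z|^2/L^2)^{1/2}$ and $w=t^\alpha\le(1+|z|)^\alpha$. There is a radial function $b$ on $\R^k$ with $-\Delta b=L^{-2}t^{-k-\nu}$ and $|\partial^jb|\le C_jL^{-j}t^{2-k+\nu-j}$. Let $H$ and $P$ be smooth radial functions on $\R^l$ with integral one, where $H$ is supported in $\{|\xi|\le\frac12\}$, and $P$ is a multiple of $\exp(-1/(1-|\xi|^2))$ for $|\xi|<1$ and is zero otherwise. For small $\varepsilon>0$ put
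\[
u=\varepsilon b\,w^{-l}H(x'/w),\qquad S=\varepsilon L^{-2}t^{-k-\nu}w^{-l},\qquad\beta=\frac{n-1}k .
\]
For each $z$, the function $\Delta_zu+SP(x'/w)$ is radial in $x'$ and has integral zero. So the equation
\[
-k\Delta_{x'}q=\beta\big(\Delta_zu+SP(x'/w)\big)
\]
has a smooth radial solution $q$ which vanishes for $|x'|\ge w$. Define
\[
g=e^{2u}\,dx'^2+e^{2q-2(l-1)u/k}\,dz^2 .
\]
This metric is Euclidean outside $F_{k,\alpha}$. The terms $\Delta_{x'}u$ cancel in its linearized scalar curvature, and we find
\begin{equation}\label{eq:R}
R_g=2\beta SP(x'/w)-2(k-1)\Delta_zq+O\big(|g-\bar g||\partial^2g|+|\partial g|^2\big).
\end{equation}

For $|x'|\le w/2$ we have $P\ge c$ and
\[
|\partial_z^j\partial_{x'}^iu|\lesssim\varepsilon\,t^{2-k+\nu}w^{-l-i}(Lt)^{-j}.
\]
The function $q$ obeys the same bounds multiplied by $(w/Lt)^2$. Relative to $S$, the two error terms in \eqref{eq:R} are thus at most $CL^{-2}t^{2\nu+2\alpha-2}$ and $C\varepsilon L^2t^{4-k+3\nu-\alpha(l+2)}$. Both exponents of $t$ are nonpositive.

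For $|x'|\ge w/2$ we have $u=0$ and $q=Sw^2\Pi(x'/w)$. Here $\Pi$ is radial, vanishes for $|\xi|\ge1$ and solves $-k\Delta\Pi=\beta P$, so $|\Pi|+|\nabla\Pi|+|\nabla^2\Pi|\lesssim P$. The error terms are then at most $C(L^{-2}+\varepsilon)SP$.

Choosing first $L$ large and then $\varepsilon$ small, we get $R_g\ge\beta SP(x'/w)$ everywhere. Also $|g-\bar g|\lesssim\varepsilon$, because $k+\alpha l\ge2+\nu$. So $g$ is complete, and it is the first of the required metrics.

For the second, let $f>0$ be smooth and equal to $|x|^{2-n}$ outside $B_{1/4}$. Outside this ball, $|\Delta_gf|\lesssim|g-\bar g||\partial^2f|+|\partial g||\partial f|$. From now on constants may depend on $L$. For $|x'|\le w/2$ this expression is at most $CS\,t^{3-n-\alpha+2\nu}\le CS$, and for $|x'|\ge w/2$ it is at most $CSP$. On $\overline{B_{1/4}}$ the scalar curvature is positive. Hence $|\Delta_gf|\le CR_g$ on $\R^n$. For small $s>0$ we therefore have $(1-sf)R_g+as\Delta_gf\ge0$, so the complete metric $(1-sf)^{\frac4{n-2}}g$ has nonnegative scalar curvature. Outside $F_{k,\alpha}$ it is the Schwarzschild metric of mass $-2s$.
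\end{proof}

\end{document}
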